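\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cV{\mathcal{V}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fp{\mathfrak{p}}
\newcommand\sg{\mathsf{g}}
\newcommand\se{\mathsf{e}}
\newcommand\one{\mathbf{1}}
\newcommand\hH{\widehat{H}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
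\newcommand\Ext{\operatorname{Ext}}
\newcommand\Tube{\operatorname{Tube}}
\newcommand\rad{\operatorname{rad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Vect{\operatorname{Vec}}
\newcommand\inpr[2]{\langle{#1,#2}\rangle}

\title{Quadratic fusion categories of type ${}^2A_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a new infinite series of quadratic fusion categories. For every positive integer $N\equiv1\bmod 6$ we obtain a pseudo-unitary fusion category whose group of invertible objects is $G\times\Gamma$, with $|G|=N$ and $|\Gamma|=N+4$, and which has a simple object $\rho$ satisfying $\rho^2=\sum_{g\in G}g+N\sum_{0\neq c\in\Gamma}c\rho$. De-equivariantization gives a multiplicity-free series. None of these categories is Morita equivalent to a near-group or generalized Haagerup category.

The categories are first constructed in characteristic $2$, as the fixed points of an involution of a category of type $A_2$. We then determine the principal block of the Drinfeld center, and deduce that the obstruction to lifting to characteristic zero vanishes.
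\end{abstract}

\maketitle

\section{Introduction}

The first finite depth subfactors with no apparent origin in groups or quantum groups were constructed by Asaeda and Haagerup \cite{AH}. Both of their examples lead to \emph{quadratic} fusion categories, those in which the invertible objects act transitively on the non-invertible simple objects. Izumi \cite{Iz01} proposed two infinite series of such categories, the near-group categories and the generalized Haagerup categories, and reduced their existence to polynomial equations. Evans and Gannon \cite{EG11,EG14} solved these equations for many small groups and conjectured formulas for the modular data.

Grossman and Izumi \cite{GI1} described the Drinfeld centers of generalized Haagerup categories for even groups and of their orbifolds, including the Asaeda-Haagerup categories. Their computations led to a list of conjectural infinite families, which was developed further in \cite{GI2}. The quadratic categories in these families have fusion rules of a common shape, called type $(P,Q,m)$ in \cite{GI2}. The group of invertible objects is $P\times Q$, the stabilizer of a non-invertible simple object $\rho$ is $Q$, and
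$$\rho\bar\rho=\sum_{g\in Q}g+m|Q|\sum_{h\in P}h\rho .$$

The two original series are now known to be infinite. Huang \cite{Hu} and Gannon, Schopieray and Yadav \cite{GSY} constructed Haagerup-Izumi categories for all odd cyclic groups. Radchenko and Wheeler \cite{RW} attached a near-group category to every matrix in $SL_2(\Z)$ of trace greater than $2$, using special values of Faddeev's quantum dilogarithm. The centers and de-equivariantizations of these categories are studied in \cite{GRW,SWY}. All of these examples are again of type $(P,Q,m)$.

It is natural to ask whether this picture accounts for all infinite series of quadratic categories with irrational dimensions. Our main result shows that it does not.

\begin{theorem}\label{main}
Let $\gamma\in SL_2(\Z)$ have trace $N+2$, where $N>0$ and $N\equiv1\bmod6$. Let
$$G=\Z^2/\Z^2(\gamma-1),\qquad \Gamma=\Z^2/\Z^2(\gamma+1),$$
which have orders $N$ and $N+4$. There is a pseudo-unitary fusion category $\cC_\gamma$ over $\C$ whose simple objects are the invertible objects $G\times\Gamma$ and the objects $c\rho$, $c\in\Gamma$, with $\bar\rho=\rho$ and
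\begin{equation}\label{rules}
g\rho=\rho g=\rho\quad(g\in G),\qquad c\rho=\rho c\quad(c\in\Gamma),\qquad
\rho^2=\sum_{g\in G}g+N\sum_{0\neq c\in\Gamma}c\rho .
\end{equation}
It is not Morita equivalent to any quadratic category of type $(P,Q,m)$.
\end{theorem}

When $N$ is a square, an orbifold of $\cC_\gamma$ is multiplicity free. Its fusion rules look like the generalized Haagerup rules with one subgroup deleted.

\begin{cor}\label{maincor}
Let $l$ be prime to $6$. There is a pseudo-unitary fusion category with group of invertible objects $B=\Z_l\times\Z_{l^2+4}$ and distinct non-invertible simple objects $h\rho$, $h\in B$, such that $\rho\cdot(g,c)=(-g,c)\cdot\rho$ and
$$\rho^2=1+\sum_{h\in B\setminus\Z_l}h\rho .$$
It is not Morita equivalent to any quadratic category of type $(P,Q,m)$.
\end{cor}

We claim no novelty for $N=1$, which appears to be the category that Xu \cite[Section 3.2]{Xu} obtained from the conformal inclusion $SU(4)_6\subset SU(10)_1$. We do not prove that our categories are unitary, and we do not treat other values of $N$.

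The construction is guided by an analogy with finite groups of Lie type. Let $\epsilon>1$ be the eigenvalue of $\gamma$. The near-group category of $\gamma$ behaves like a category attached to a Borel subgroup of $PGL_2$ over a ``field with $\epsilon$ elements''. The category $\cC_\gamma$ plays the same role for the unitary group $U_3$, which is the group of fixed points of an involution of $GL_3$ over the quadratic extension. We do not write down its $6j$-symbols. Instead the proof has three steps.
\begin{itemize}
\item We glue two copies of the near-group category of $\gamma^2$ into a category $\cB$ of type $A_2$, defined over a $2$-adic ring and carrying an involution $\sigma$.
\item In characteristic $2$, Tate cohomology of $\sigma$ is a monoidal functor. It turns $\cB$ into a fusion category with the rules \eqref{rules}.
\item The global dimension of that category is zero, so the lifting theorem of Etingof, Nikshych and Ostrik \cite{ENO} does not apply. We show that the obstruction group vanishes nevertheless, by computing the beginning of the projective resolution of the unit object in the Drinfeld center.
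\end{itemize}

Several of the ideas come from elsewhere. The presentation of $\cB$ is modelled on the diagrammatic calculus for Soergel bimodules \cite{EK}. The second step is a categorical form of the Brauer construction and the Glauberman correspondence; see \cite{TV} for its use in base change and \cite{EO} for the underlying semisimplification. The proof of multiplicity one adapts Gelfand's trick, which is applied to tube algebras in \cite{Iz01,GI1}. The block structure that we find is the one familiar from $U_3(q)$ at primes dividing $q^2-q+1$ \cite{Ge}.

The paper is organized as follows.

In Section \ref{prelim} we collect what we need about near-group categories, tube algebras and Tate cohomology.

In Section \ref{A2} we construct $\cB$, and in Section \ref{fixed} we compute its fixed points.

In Section \ref{block} we describe the principal block of $\cZ(\cB)$.

In Section \ref{lift} we prove that the obstruction vanishes.

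In Section \ref{deeq} we finish the proofs of Theorem \ref{main} and Corollary \ref{maincor} and give examples.

\section{Preliminaries}\label{prelim}

We fix $\gamma$ as in Theorem \ref{main}. After conjugating in $SL_2(\Z)$, we may assume that its lower left entry is positive. Let
$$A=\Z^2/\Z^2(\gamma^2-1),\qquad n=|A|=N(N+4),$$
so that $n$ is prime to $6$. Multiplication by $\gamma$ is an involution $\theta$ of $A$. We identify its $+1$ and $-1$ eigenspaces with $G$ and $\Gamma$.

Let $K$ be a finite extension of the completed maximal unramified extension of $\mathbb{Q}_2$, which we enlarge when convenient. Let $\cO$ be its ring of integers, $\fp$ the maximal ideal, and $k=\cO/\fp=\overline{\mathbb{F}}_2$. A fusion category over $\cO$ is a rigid $\cO$-linear monoidal category with a finite set of ``simple'' objects, including the unit, such that $\Hom(x,y)=\delta_{x,y}\cO$ for simple $x,y$ and every object is a finite direct sum of simple ones. It gives fusion categories over $K$ and $k$ with the same fusion rules.

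\subsection{Graded monoidal categories}
Let $T$ be an abelian group of odd order with a symmetric bicharacter $\chi$. We regard $\Vect_T$ as braided by $\chi$, with trivial associator. Given a monoidal category $\cE$ and a braided functor $\Vect_T\to\cZ(\cE)$, put $\Hom^t(x,y)=\Hom(t\otimes x,y)$. This gives a $T$-graded category $\cE^\bullet$, whose tensor product satisfies the twisted interchange law
\begin{equation}\label{inter}
(f\otimes1)(1\otimes f')=\chi(\deg f,\deg f')(1\otimes f')(f\otimes1).
\end{equation}
Conversely, a graded category with such a tensor product gives an ordinary monoidal category with a central functor from $\Vect_T$. One adjoins degree shifts, direct sums and summands, and keeps the morphisms of degree zero \cite{MP}. Morphisms have degree zero unless we say otherwise.

\subsection{Near-group categories}
We use the following result.

\begin{theorem}[{\cite[Theorem 2 and Section 5]{RW}}]\label{RW}
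The group $A$ carries a nondegenerate quadratic form and a finite quantum dilogarithm $E=F^+_{\gamma^2}$, whose values are algebraic and, since $n$ is odd, are $2$-adic units. Izumi's formulas \cite[Section 5]{Iz01} with this input define endomorphisms of the Leavitt algebra with generators $S_x,T_x$ $(x\in A)$. These generate a fusion category $\cN$ with invertible objects $A$ and one other simple object $a$, where $a^2=\sum_{x\in A}x+na$.
\end{theorem}

The dimension $d$ of $a$ satisfies $d^2=n+nd$, so it is a $2$-adic unit. The coefficients in Izumi's formulas are products of roots of unity, values of $E$, and powers of $\sqrt n$ and of the square root of a root of this equation. Thus $\cN$ is a fusion category over $\cO$. We put
$$q=1+d=d^2/n,\qquad\text{so that}\qquad q+q^{-1}=n+2 .$$
Then $1+q$ is a unit, because its norm is $n+4$, while $1+q+q^2=(n+3)q$ is not.

\begin{lemma}
The quadratic form and the function $E$ are invariant under $\theta$.
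\end{lemma}

\begin{proof}
For the quadratic form this is clear from its definition in \cite{RW}. Let $\xi$ be the fixed point of $\gamma$ with $\gamma(\xi,1)^{\mathrm t}=\epsilon(\xi,1)^{\mathrm t}$. For $u\in\Z^2$ non-zero in $A$, put $w=u_1\xi+u_2$ and $z=w/(\epsilon^{-2}-1)$. In the notation of \cite[Section 2.2]{RW}, $E(u)$ is a constant times $\Phi_{\gamma^2,u_1,0}(z;\xi)$. Let $u'=u\gamma^{-1}$. We have
$$\Phi_{\gamma^2,i,0}(z)=\Phi_{\gamma,j,0}(z/\epsilon)\Phi_{\gamma,i,j}(z)\ \text{ for all } i,j,\qquad
\Phi_{\gamma,0,0}(z+w)=\Phi_{\gamma,u_1,u_1'}(z).$$
Since $z/\epsilon^2=z+w$, both $\Phi_{\gamma^2,u_1,0}(z)$ and $\Phi_{\gamma^2,u'_1,0}(z/\epsilon)$ are equal to $\Phi_{\gamma,u_1',0}(z/\epsilon)\Phi_{\gamma,u_1,u_1'}(z)$. Hence $E(u)=E(u')$.
\end{proof}

Thus $S_x\mapsto S_{\theta x}$, $T_x\mapsto T_{\theta x}$ defines a strict involution $\theta$ of $\cN$.

The invertible objects of $\cN$ have half-braidings, which define a braided functor $\Vect_A\to\cZ(\cN)$ \cite[Section 6]{Iz01}. We denote the bicharacter in \eqref{inter} by $\inpr{\cdot}{\cdot}$. It is symmetric, nondegenerate and $\theta$-invariant. The algebra $\End^\bullet(a)$ has a basis $e^x$, $x\in A$, with $\deg e^x=x$ and $e^xe^y=e^{x+y}$.

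On a word $a^m$, let $e_i^x$ be $e^x$ acting on the $i$th letter. We regard the $e_i$ as a basis of $\Z[\frac12]^m$, with the skew form $\omega(e_i,e_j)=1$ for $i<j$. For a vector $v$, let $v^x$ be the corresponding Weyl-ordered product. Thus $x\mapsto v^x$ is a representation of $A$, and
$$u^xv^y=\inpr xy^{\omega(u,v)}v^yu^x,\qquad u^xv^x=\inpr xx^{\omega(u,v)/2}(u+v)^x .$$
Products of such elements are called \emph{monomials}. A morphism $f$ is \emph{fixed by} $v$ if $v^xf=f$ for all $x$. If $v$ has degree zero, write $v^x=\sum_c\inpr cx p_c(v)$ with projections $p_c(v)$. For a function $h$ on $A$ put $h(v)=\sum_ch(c)p_c(v)$. For the Gaussian $\sg(c)=\inpr cc^{1/2}$ we have
\begin{equation}\label{trans}
\sg(v)u^x\sg(v)^{-1}=(u+\omega(v,u)v)^x .
\end{equation}
In particular
\begin{equation}\label{braid}
\sg(v+w)=\sg(v)\sg(w)\sg(v)^{-1}=\sg(w)^{-1}\sg(v)\sg(w)\qquad\text{if }\omega(v,w)=1 .
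\end{equation}
We put $U_i=e_{i+1}-e_i$ and $u_i=\sg(U_i)$, so that $\omega(U_1,U_2)=1$.

In this notation Izumi's formulas give the following. The morphisms $s=S_0:1\to aa$ and $\Delta=T_0:a\to aa$ are $\theta$-invariant and satisfy
$$U_1^xs=s,\qquad \Delta e^x=e_1^x\Delta .$$
The morphisms $e_1^xs$ and $U_1^x\Delta$, for $x\in A$, decompose $aa$ into $n$ shifts of $1$ and $n$ copies of $a$.

We write $\Delta_i$ for $\Delta$ applied to the $i$th letter, and $s_i$ for the morphism which inserts $s$ in positions $i,i+1$. Let
$$\cV=\{f:a\to aaa;\ fe^x=e_1^xf\text{ for all }x\},\qquad \tilde s=u_1u_2s_1 .$$
By \eqref{trans}, $\tilde s$ belongs to $\cV$ and is fixed by $U_2$, and the same is true of $s_2$. For $f:a\to aaa$, define its rotation $\cR f$ by $(f\otimes1)s=(1\otimes\cR f)s$, and put $\cS=u_1u_2\cR$.

\begin{lemma}\label{rankone}
There is a unit $\kappa$ such that the following hold.
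\begin{itemize}
\item[(1)] $\Delta_2s=\kappa^{-1}u_2\Delta_1s$.
\item[(2)] The elements $p_c(U_2)\Delta_1\Delta$, $c\in A$, together with either $\tilde s$ or $p_0(U_2)\Delta_2\Delta$, form a basis of $\cV$.
\item[(3)] $\cS$ preserves $\cV$, and
$$\cS(h(U_2)\Delta_1\Delta)=\kappa^2h(-U_2)\Delta_2\Delta,\qquad \cS^2=\kappa^3u_2,\qquad \cS\tilde s=\kappa^3s_2 .$$
\item[(4)] If $\omega(v,w)=1$ and $f$ is fixed by $v$, then $\sg(w)\sg(v)^2\sg(w)f=\kappa^3f$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Delta'=u_1^{-1}\Delta$, which satisfies $\Delta'e^x=e_2^x\Delta'$.

(1) $\Hom(1,aaa)$ is the irreducible module of the Heisenberg group generated by $U_1,U_2$. Both $\Delta_1s$ and $\Delta_2's$ generate the line fixed by $e_3-e_1$, so $\Delta_1s=\kappa\Delta_2's$ for a unit $\kappa$.

(2) The first basis is obtained by taking invariants of $f\mapsto e_1^xfe^{-x}$ in the decomposition of $(aa)a$. Let $s^*$ and $\Delta^*$ be the projections dual to $s$ and $\Delta$ in the decomposition of $aa$. The morphism $(s^*\otimes1)\Delta_2$ is non-zero modulo $\fp$ by rigidity, and is invariant under right multiplication by $U_1^x$. So it is a unit multiple of $\Delta^*p_0(U_1)$. Hence $(s^*\otimes1)\Delta_2\Delta$ is a unit, and so is the coefficient of $\tilde s$ in $\Delta_2\Delta$.

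(3) By (1), $\cR(\Delta_1\Delta)=\kappa^2\Delta_2'\Delta'$ and $\cR(\Delta_2\Delta)=\kappa\Delta_1\Delta'$. We have $u_1u_2\Delta_2'\Delta'=\Delta_2\Delta$. We also have $\Delta_1\Delta'=\sg(U_1+U_2)^{-1}\Delta_1\Delta$, so \eqref{braid} gives $u_1u_2\Delta_1\Delta'=u_2\Delta_1\Delta$. Moreover $\cS h(U_2)=h(-U_2)\cS$. This proves the first formula and $\cS(\Delta_2\Delta)=\kappa u_2\Delta_1\Delta$. Together with (2), these give the second formula. The third follows from the second, since $\cS s_2=\tilde s$.

(4) The third formula says that $u_2u_3u_1u_2$ acts on $s_1s$ by $\kappa^3$. The vector $U_1+U_3$ commutes with all $U_i$ and fixes $s_1s$, so we may replace $u_3$ by $u_1$. The elements $U_1^x,U_2^x$ generate a full matrix algebra, in which $p_0(U_1)$ is minimal. Hence $u_2u_1^2u_2p_0(U_1)=\kappa^3p_0(U_1)$, which is the claim.
\end{proof}

\subsection{The tube algebra}
Let $\cE$ be a spherical fusion category over $\cO$ or $k$. We recall some standard facts (see \cite{Iz00,ENO}). Let $F:\cZ(\cE)\to\cE$ be the forgetful functor and $I$ the induction functor. Then
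$$\Hom(I(x),M)=\Hom(x,F(M)),\qquad \Hom(I(x),I(y))=\bigoplus_z\Hom(xz,zy),$$
where $z$ runs over simple objects. The objects $I(x)$ are projective generators, and the sum of these Hom spaces over simple $x,y$ is the tube algebra $\Tube\cE$. We picture its elements as diagrams in an annulus, with $z$ labelling a loop around the hole.

The categorical trace of the component $z=1$ makes $\Tube\cE$ a symmetric algebra. Over $K$ it is semisimple, and the Schur element of a simple object $V\in\cZ(\cE)$ is $\dim\cE/\dim V$. If $\dim\cE$ is a unit, then $\Tube\cE$ is separable over $\cO$. The \emph{constituents} of an object over $\cO$ are its simple summands over $K$. We write $[V:x]$ for the multiplicity of $x$ in $F(V)$.

For a fusion category $\cE$ over $k$, the Davydov-Yetter cohomology is
\begin{equation}\label{DY}
H^i(\cE)=\Ext^i_{\cZ(\cE)}(\one,\one).
\end{equation}
This is proved in \cite{FGS}, with Ext taken relative to $\cE$; since $\cE$ is semisimple, that is the ordinary Ext. The obstructions to lifting the associator of $\cE$ to the Witt vectors $W(k)$ lie in $H^4(\cE)$. The obstructions to lifting an isomorphism between tensor autoequivalences lie in $H^2(\cE)$ \cite[Sections 7 and 9]{ENO}.

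\subsection{Tate cohomology}\label{tate}
For an $\cO$-lattice or $k$-vector space $L$ with an involution $\sigma$, let $\hH(L)$ be the kernel of $1+\sigma$ modulo its image, computed on $L/\fp L$. This is a monoidal functor, and $\hH(L)=0$ if and only if $L$ is a free module for $\langle\sigma\rangle$.

We call a lattice \emph{pure} if it has a basis permuted by $\sigma$ or a basis permuted by $-\sigma$. In that case $\dim\hH(L)=|\tr\sigma|$. Equivariant direct summands of pure lattices are pure, by the Krull-Schmidt theorem.

Let $\cE$ be a spherical fusion category over $\cO$ with an involution $\sigma$ preserving the spherical structure. Let $\widehat\cE$ be the category of $\sigma$-equivariant objects, with morphism spaces $\hH(\Hom(x,y))$. Modulo $\fp$, an equivariant object is a sum of $\sigma$-fixed simple objects and of induced objects $x\oplus\sigma x$, and the latter become zero. Hence $\widehat\cE$ is a spherical fusion category over $k$. Its simple objects are the $\sigma$-fixed simple objects of $\cE$, and its fusion coefficients are $\dim\hH(\Hom(z,xy))$.

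An equivariant object $M$ of $\cZ(\cE)$ gives an object $\widehat M$ of $\cZ(\widehat\cE)$. The assignment $M\mapsto\widehat M$ is monoidal, and $\widehat{I(x)}=I(x)$. If $P$ is an equivariant summand of some $I(x)$, then $\widehat P$ is projective and
$$\Hom(\widehat P,\widehat M)=\hH(\Hom(P,M)).$$

\section{A category of type $A_2$}\label{A2}

Let $T=A\alpha_a\oplus A\alpha_b$. Let $\chi(x\alpha_i,y\alpha_j)$ be $\inpr xy$ if $i=j$ and $\inpr xy^{-1/2}$ if $i\neq j$. This bicharacter is nondegenerate because $3\nmid n$. The group $S_3$, with Coxeter generators $a,b$, acts on $T$ as it does on the root lattice.

Let $\cN_a$ and $\cN_b$ be two copies of $\cN^\bullet$, with generating objects $a$ and $b$, graded by $A\alpha_a$ and $A\alpha_b$. Our notation extends to words in $a$ and $b$. For $i<j$, we now have $\omega(e_i,e_j)=1$ if the $i$th and $j$th letters agree, and $\omega(e_i,e_j)=-\frac12$ otherwise. When the letters in positions $i$ and $i+2$ agree, we put $X_i=e_{i+2}-e_i$ and $\sg_i=\sg(X_i)$. In an alternating word,
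$$\omega(X_{i+1},X_i)=\omega(X_i,X_{i+2})=1,\qquad\omega(X_i,X_{i+3})=0 .$$

\begin{definition}
Let $\lambda=\kappa^{-1}$. Let $\cB^\bullet$ be the $T$-graded monoidal category generated by $\cN_a$, $\cN_b$ and two isomorphisms $aba\to bab$ and $bab\to aba$, both denoted by $\beta$. We write $\beta_i$ for $\beta$ applied in positions $i,i+1,i+2$. The relations, for both choices of the first letter, are
\begin{gather}
\beta e_1^x=(e_2+e_3-e_1)^x\beta,\qquad \beta e_2^x=e_1^x\beta,\qquad\beta e_3^x=e_2^x\beta,\label{B1}\\
\beta^2=\lambda\sg_1,\label{B2}\\
\beta_1\beta_2\Delta_1=\Delta_3\beta,\qquad \beta_1\beta_2s_1=s_3.\label{B3}
\end{gather}
\end{definition}

The linear map in \eqref{B1} preserves degrees and $\omega$, and sends $X_1$ to $-X_1$. Its square is conjugation by $\sg_1$, as \eqref{B2} requires.

For $w\in S_3$, let $\cA_w$ be the graded algebra whose basis is the set of monomials on a reduced word for $w$. We identify $\cA_{aba}$ with $\cA_{bab}$ by \eqref{B1}. Let $\cM$ be the graded category with objects $w\in S_3$, with $\End^\bullet(w)=\cA_w$, and with no other morphisms, completed under shifts, sums and summands. We complete $\cB^\bullet$ in the same way.

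\begin{theorem}\label{Bthm}
The functor $\cM\to\cB^\bullet$ which sends $w$ to a reduced word is an equivalence.
\end{theorem}

We prove this by making $\cB^\bullet$ act on $\cM$. Suppose that $aw>w$. The twisted tensor product $\cN_a\boxtimes\cA_w$ has objects $a^mw$, and it is equivalent to the part of $\cM$ spanned by $w$ and $aw$. Thus $\cM$ is a free $\cN_a$-module category, and likewise a free $\cN_b$-module category. It remains to define natural isomorphisms $\beta$ at each object $w$. At $w=1$ we use the identification of $aba$ with $bab$ in one direction, and \eqref{B2} in the other.

\begin{lemma}\label{extend}
Let $bw>w$, and let $\beta:aba\cdot w\to bab\cdot w$ satisfy \eqref{B1} and commute with $\cA_w$. There is a unique such isomorphism at $bw$ for which \eqref{B3}, with first letter $a$, holds at $w$. This relation then holds at $bw$ as well. The same is true with $a$ and $b$ exchanged.
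\end{lemma}

\begin{proof}
Relation \eqref{B1} extends to an isomorphism $\cN_a\boxtimes\cA_{ba}\cong\cA_{ba}\boxtimes\cN_b$. It is the identity on $\cA_{ba}$, and it sends a morphism of degree $x$ in $\cN_a$ to the Weyl-ordered product of $(e_2-e_1)^x\in\cA_{ba}$ with the same morphism in $\cN_b$. So we have two functors from $\cN_a\boxtimes\cA_{ba}\boxtimes\cA_w$ to $\cM$, which send the $m$th object to $a^mba\cdot w$ and to $ba\,b^m\cdot w$.

These functors agree for $m=0$, and $\beta$ identifies them for $m=1$. There are no morphisms between these two objects, and every object is a sum of their shifts. Hence there is a unique natural isomorphism $\beta^{(m)}$ which extends these identifications.

The morphism $\beta^{(m+1)}(1_a\otimes\beta^{(m)})^{-1}$ satisfies \eqref{B1} and is natural in $b^mw$. We take it as the definition of $\beta$ at $b^mw$. Then \eqref{B3} expresses the naturality of $\beta^{(m)}$ with respect to $\Delta$ and $s$. Uniqueness holds because $aa$ is the sum of the images of monomials applied to $\Delta$ and $s$.
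\end{proof}

Using Lemma \ref{extend} and \eqref{B2}, we define both isomorphisms $\beta$ at $a$ and $b$, and then at $ab$ and $ba$. At the longest element, the lemma defines one of them on the word $aba\cdot bab$ and the other on $bab\cdot aba$. All relations now hold, except possibly \eqref{B2} at the longest element. Put $Y=\beta_4\beta_1$, which exchanges the two alternating words of length six. The remaining relation is equivalent to $Y^2=\lambda^2\sg_1\sg_4$.

We introduce the abbreviations $D_i=\beta_{i+1}\Delta_i$ and $C_i=\beta_{i+1}s_i$. Then \eqref{B2} and \eqref{B3} give
\begin{equation}\label{DC}
D_i\beta_i=\beta_i\Delta_{i+2},\qquad \beta_is_{i+2}=\lambda\sg_iC_i .
\end{equation}
For the first equation, note that $\Delta_{i+2}$ commutes with $\sg_i$. We use \eqref{DC} only when $\beta_i$ is followed by at most two letters, where it is already established. It implies the following identities, together with their shifts by one position:
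\begin{equation}\label{moves}
\begin{aligned}
D_2D_1&=D_1\Delta_3,& C_2\Delta_1&=\lambda^{-1}\sg_2^{-1}D_1s_3,\\
D_2C_1&=C_1\Delta_2,& C_2s_1&=\lambda^{-1}\sg_2^{-1}C_1s_2 .
\end{aligned}
\end{equation}
By the definition of $\beta$ at the longest element,
\begin{equation}\label{Ydef}
YD_1=D_3\beta_1,\qquad YC_1=C_3 .
\end{equation}
Let $\Theta=D_2\beta_2\beta_3:aaaba\to ababab$, and define $\Theta$ in the same way with the letters exchanged. From \eqref{B3} and \eqref{moves} we get
\begin{equation}\label{Theta}
\Theta\Delta_1=D_1\Delta_3\beta_2,\quad\Theta\Delta_2=D_3D_2\beta_2,\quad\Theta s_1=C_1\Delta_2\beta_1,\quad\Theta s_2=D_2s_4 .
\end{equation}
On monomials, $\Theta$ and $Y$ act as follows:
\begin{align*}
\Theta:&\quad U_1\mapsto X_1+X_2,\quad U_2\mapsto X_4,\quad e_5-e_1\mapsto X_1,\\
Y:&\quad X_1\mapsto-X_1,\quad X_2\mapsto X_1+X_3+X_4,\quad X_3\mapsto X_2,\quad X_4\mapsto-X_4 .
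\end{align*}
For $f\in\cV$ we abbreviate $\Theta(f\otimes1_{ba})$ to $\Theta f$.

\begin{lemma}\label{Ytop}
For $f\in\cV$ we have $Y\Theta f=\lambda^2\Theta(\cS f)\beta$.
\end{lemma}

\begin{proof}
By \eqref{Theta}, \eqref{Ydef} and \eqref{DC}, we have $Y\Theta\Delta_1=D_3D_1\beta_1\beta_2$. Hence
$$Y\Theta\Delta_1\Delta_1=D_3D_1\Delta_3\beta=D_3D_2D_1\beta=\Theta\Delta_2\Delta_1\beta .$$
Since $Y$ reverses $X_4$, Lemma \ref{rankone}(3) gives the claim for $f=h(U_2)\Delta_1\Delta$.

Next, $Y\Theta s_1=C_3\Delta_2\beta=\lambda^{-1}\sg_3^{-1}\Theta s_2\beta$. Therefore
$$Y\Theta\tilde s=\lambda^{-1}\sg(X_3+X_4)\sg_4\sg_3^{-1}\Theta s_2\beta=\lambda^{-1}\sg_4\Theta s_2\beta=\lambda^{-1}\Theta s_2\beta,$$
where we used \eqref{braid} and the fact that $X_4$ fixes $\Theta s_2$. Since $\cS\tilde s=\lambda^{-3}s_2$, this is the claim for $f=\tilde s$.
\end{proof}

\begin{lemma}\label{Ysq}
$Y^2=\lambda^2\sg_1\sg_4$.
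\end{lemma}

\begin{proof}
Let $\Xi=(\lambda^2\sg_1\sg_4)^{-1}Y^2$. It commutes with all monomials and with $Y$. Decomposing the alternating word of length six from right to left, we see that it is the sum of the images of monomials applied to the following seven morphisms:
$$D_3D_2D_1,\quad C_3\Delta_2,\quad D_3D_2C_1,\quad D_3C_2\Delta_1,\quad D_3C_2s_1,\quad C_3s_2\Delta_1,\quad C_3s_2s_1 .$$
We show that $\Xi$ fixes each of them. We may change each one by an invertible combination of monomials.

The first two then have the form $\Theta f$ with $f\in\cV$. By Lemmas \ref{Ytop} and \ref{rankone}(3),
$$Y^2\Theta f=\lambda\Theta u_2f\beta^2=\lambda^2\sg_4\sg_1\Theta f .$$

For the third and fourth, let $\psi=\Theta\Delta_1s_1$. Lemma \ref{rankone}(1) gives $D_3D_2C_1=\Theta\Delta_2s_1=\lambda\sg_4\psi$. Using \eqref{moves},
$$Y\psi=D_3D_1s_3=\lambda\sg_2D_3C_2\Delta_1=\lambda\sg_2C_2\Delta_1\Delta_2=D_1s_3\Delta_2 .$$
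Hence $Y^2\psi=\lambda\sg_1D_3C_1\Delta_2=\lambda\sg_1D_3D_2C_1=\lambda^2\sg_1\sg_4\psi$. So $\Xi$ fixes $\psi$ and $Y\psi$, which settles both morphisms.

For the last three we make an observation. Suppose that $\psi$ is fixed by $X_3$ and $X_2+X_4$. The vector $X_2+X_3+X_4$ commutes with $X_2,X_3,X_4$ and fixes $\psi$. So in a product of $\sg_2,\sg_3,\sg_4$ applied to $\psi$, we may replace $\sg_4$ by $\sg(X_2+X_3)=\sg_3\sg_2\sg_3^{-1}$. Lemma \ref{rankone}(4) then gives $\sg_2\sg_3\sg_4\psi=\lambda^{-3}\psi$, that is,
\begin{equation}\label{obs}
\sg_3^{-1}\sg_2^{-1}\psi=\lambda^3\sg_4\psi .
\end{equation}
This applies to $\psi'=D_1s_3s_2$ and to $\psi''=C_1s_2s_1$. Applying \eqref{moves} twice, followed by \eqref{obs}, we get
$$C_3s_2\Delta_1=\lambda^{-2}\sg_3^{-1}\sg_2^{-1}\psi'=\lambda\sg_4\psi',\qquad C_3s_2s_1=\lambda^{-2}\sg_3^{-1}\sg_2^{-1}\psi''=\lambda\sg_4\psi'' .$$
Now $Y\psi'=\lambda\sg_1D_3C_1s_2$, and
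$$D_3C_1s_2=\lambda\sg_2D_3C_2s_1=\lambda\sg_2C_2s_1\Delta_1=C_1s_2\Delta_1 .$$
Thus $Y^2\psi'=\lambda\sg_1C_3s_2\Delta_1=\lambda^2\sg_1\sg_4\psi'$, which settles the fifth and sixth morphisms.

Finally $Y\psi''=C_3s_2s_1=\lambda\sg_4\psi''$, so $Y^2\psi''=\lambda^2\sg_4^2\psi''$. The morphism $\psi''$ is also fixed by $X_1+X_2$, and hence by $X_1-X_4$. Therefore $\sg_4^2\psi''=\sg_1\sg_4\psi''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bthm}]
By Lemma \ref{Ysq}, $\cB^\bullet$ acts on $\cM$. The functor $\iota:\cM\to\cB^\bullet$ in the statement is a module functor for $\cN_a$ and $\cN_b$, since $\cM$ is free over each of them. It commutes with $\beta$ at the object $1$. By the uniqueness in Lemma \ref{extend}, it commutes with $\beta$ at every object. So $\iota$ is a $\cB^\bullet$-module functor with $\iota(1)=1$. Hence $\iota$ and the functor $x\mapsto x\cdot1$ are mutually inverse.
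\end{proof}

\section{Fixed points in characteristic $2$}\label{fixed}

Let $\cB$ be the ordinary monoidal category associated to $\cB^\bullet$. It is rigid, since its generators are. By Theorem \ref{Bthm} it is a fusion category over $\cO$, with simple objects
$$t\in T,\qquad ta\ \ (t\in T/A\alpha_a),\qquad tb\ \ (t\in T/A\alpha_b),\qquad ab,\qquad ba,\qquad\rho_c\ \ (c\in A).$$
Here $\rho_c$ is the image of $p_c(X_1)$ on $aba$. Tensoring with $x\alpha_a+y\alpha_b$ shifts $c$ by $\pm(x-y)$. Writing $\varrho=\sum_c\rho_c$, we have
\begin{equation}\label{Bfus}
a\rho_c=\rho_cb=ba+\varrho,\qquad b\rho_c=\rho_ca=ab+\varrho .
\end{equation}

The squared norms of the simple objects are $1$, $d^2$, $d^4$ and $d^6/n^2$. So $\cB$ is pseudo-unitary under a complex embedding with $d>0$. It therefore has a canonical spherical structure \cite[Proposition 8.23]{ENO}, which is preserved by all autoequivalences. The dimensions $1$, $d$, $d^2$ and $d^3/n=qd$ are units, and
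$$\dim\cB=n^2(1+q)(1+q+q^2)\in\fp .$$

The presentation of $\cB$ has two commuting involutions. One is $\theta$, and the other is the exchange $\tau$ of $a$ and $b$. We put
$$\sigma=\theta\tau,\qquad x^\ddagger=\tau(x)^* .$$
Since $\beta$ reverses $X_1$, we have $\tau\rho_c\cong\rho_{-c}$. All morphisms $1\to ababab$ are fixed by $X_1-X_4$, as we saw at the end of the proof of Lemma \ref{Ysq}. Hence $\rho_c^*\cong\tau\rho_c$, that is, $\rho_c^\ddagger\cong\rho_c$.

The $\sigma$-fixed simple objects are $t_x=x\alpha_a+\theta(x)\alpha_b$ for $x\in A$, and $\rho_c$ for $c\in\Gamma$. We identify the group of the $t_x$ with $A=G\times\Gamma$. The subgroup $G$ fixes every $\rho_c$, and $\Gamma$ permutes the fixed $\rho_c$ simply transitively. On $G$ the bicharacter $\chi$ restricts to $\inpr\cdot\cdot$, so it is nondegenerate there.

\begin{lemma}\label{pure}
For $c\in\Gamma$, the lattice $L_c=\Hom(\rho_0,\rho_0\otimes\tau\rho_c)$ is pure. The dimension of $\hH(L_c)$ is $N$ if $c\neq0$, and it is $0$ if $c=0$.
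\end{lemma}

\begin{proof}
The lattice $L_c$ is the part of $\Hom(aba,ababab)$ on which $X_1$ has eigenvalue $0$ in both source and target, and $X_4$ has eigenvalue $c$. Let $\cV_c=p_c(U_2)\cV$. We use the decomposition in the proof of Lemma \ref{Ysq}. The monomials of degree zero which commute with $X_1$ and $X_4$ are generated by $X_1$, $X_4$ and $X_2+X_3$. Hence $L_c$ has the basis
$$[y,f]=(X_2+X_3)^y\,\Theta f\,p_0(X_1),$$
where $y\in A$ and $f$ runs over a basis of $\cV_c$.

Up to a constant, the involution of $L_c$ is $\phi\mapsto Y\sigma(\phi)\beta^{-1}$. The operator $Y$ sends $X_2+X_3$ to $X_1+X_2+X_3+X_4$. So by Lemma \ref{Ytop}, the involution is a constant multiple of
$$[y,f]\mapsto\inpr c{\theta y}\,[\theta y,\cS\theta f].$$

If $c\neq0$, then $\cV_c$ has rank one. The basis vectors with $y\notin G$ are exchanged in pairs, up to units. Those with $y\in G$ all have the same eigenvalue, because $G$ is orthogonal to $\Gamma$.

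If $c=0$, let $f_0=p_0(U_2)\Delta_1\Delta$. By Lemma \ref{rankone}, $f_0$ and $\cS\theta f_0$ form a basis of $\cV_0$. So $L_0$ is free over $\langle\sigma\rangle$.
\end{proof}

The objects $t_x$ are central, compatibly with $\sigma$. So Lemma \ref{pure} determines all products of fixed simple objects, and we obtain the following, with $\rho=\rho_0$.

\begin{theorem}\label{char2}
The category $\cC_k=\widehat\cB$ is a spherical fusion category over $k$ with the fusion rules \eqref{rules}. Its invertible objects lift to $\cZ(\cC_k)$, and the braiding on $G$ is nondegenerate.
\end{theorem}

The involution $\tau$ descends to $\cC_k$. We have $g^\ddagger=g^{-1}$ for $g\in G$, and $c^\ddagger=c$ and $(c\rho)^\ddagger=c\rho$ for $c\in\Gamma$.

\begin{cor}\label{pureend}
For $c\in\Gamma$, the lattice $\End(I(\rho_c))$ has a basis permuted by $\sigma$.
\end{cor}

\begin{proof}
This lattice is $\bigoplus_{z,y}\Hom(\rho_cz,y)\otimes\Hom(y,z\rho_c)$. The summands with $(z,y)$ not fixed are permuted freely. If $z$ and $y$ are fixed, then $\rho_cz\cong z\rho_c$ equivariantly, so the summand is the tensor product of a pure lattice with its dual.
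\end{proof}

\section{The principal block of the Drinfeld center}\label{block}

The loops labelled by $T$ generate a central subalgebra of $\Tube\cB$, which records the monodromy with the central objects $t\in T$. Since $|T|$ is odd, each block of $\Tube\cB$ belongs to one character of $T$, which we call its \emph{charge}. Let $\fb$ be the block containing the unit object $\one$. It has trivial charge, and it is stable under $\sigma$, $\tau$ and duality. We write $M_\fb$ for the component of $M$ in $\fb$.

The operation $\ddagger$ is a contravariant involution of $\cZ(\cB)$. On the tube algebra it is given by the inversion $w\mapsto1/w$ of the annulus, followed by $\tau$.

\begin{lemma}\label{multone}
The algebra $\End(I(ab)_\fb)$ is commutative.
\end{lemma}

\begin{proof}
Since $(ab)^\ddagger=ab$, the involution $\ddagger$ is an anti-automorphism of $Z=\End(I(ab))$. We compute its trace over $K$. Cut the annulus along the real axis, with the two $a$-strands in one half and the two $b$-strands in the other. This gives
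$$Z=\bigoplus_{y,z}\Hom(by,zb)\otimes\Hom(az,ya).$$
The involution exchanges the two halves and sends $(y,z)$ to $(y^\ddagger,z^\ddagger)$.

If $y^\ddagger\cong y$, let $\nu(y)=\pm1$ be the symmetry type of the pairing $y\otimes\tau y\to1$. A summand with $y^\ddagger\cong y$ and $z^\ddagger\cong z$ contributes $\nu(y)\nu(z)\dim\Hom(by,zb)$ to the trace. Every object $xx^\ddagger$ carries a nondegenerate symmetric pairing, so $\nu(y)=1$ whenever $y$ has odd multiplicity in such an object. This applies to $ab=aa^\ddagger$, to $ba=bb^\ddagger$, to $t=(t/2)(t/2)^\ddagger$ when $t^\ddagger=t$, and to $\rho_c$, which has multiplicity $n$ in $(ab)(ab)^\ddagger$.

By \eqref{Bfus}, the non-zero summands are as follows.
\begin{center}
\begin{tabular}{l|c|c|c}
$(y,z)$ & pairs & $\ddagger$-fixed pairs & rank of each factor\\ \hline
$(t,t)$ & $n^2$ & $n$ & $1$\\
$(ab,ba)$, $(ba,ab)$ & $2$ & $2$ & $n$\\
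one is $\rho_c$, the other $ab$ or $ba$ & $4n$ & $4n$ & $n$\\
$(\rho_c,\rho_{c'})$ & $n^2$ & $n^2$ & $n$
\end{tabular}
\end{center}
Thus $\operatorname{rank}Z=n^2(n^2+4n+3)$ and $\tr\ddagger=n(n^2+4n+3)$.

We have $t\otimes I(ab)\cong I(ab)$ for all $t\in T$, and $\chi$ is nondegenerate. So the $n^2$ charge components of $Z$ are isomorphic, and each has rank $n^2+4n+3$. Exactly $n$ of them, including the one of trivial charge, are preserved by $\ddagger$. The value of the trace forces $\ddagger$ to be the identity on these components, and they are therefore commutative.
\end{proof}

Let $\cB_a$ be the subcategory generated by $T$ and $a$, and define $\cB_b$ similarly. We have $\cB_a=\cN\boxtimes\Vect_{\alpha_a^\perp}$. Its dimension $n^2(1+q)$ is a unit, so $\Tube\cB_a$ is separable. Let $\se_0\in\End(I(1))$ be the average of the loops labelled by $T$.

\begin{lemma}\label{HC}
A minimal idempotent of $\Tube\cB_a$ or $\Tube\cB_b$ with a non-zero component in $\fb$ is equivalent in $\Tube\cB$ to a subidempotent of $\se_0$.
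\end{lemma}

\begin{proof}
In a symmetric order, an indecomposable projective module with endomorphism ring $\cO$ forms a block by itself. The block $\fb$ is not of this kind, since the Schur element $\dim\cB$ of $\one$ is not a unit. So an idempotent $\se$ has no component in $\fb$ if $\se(\Tube\cB)\se$ is separable.

Let $\se$ be a minimal idempotent of $\Tube\cB_a$. Every simple object outside $\cB_a$ is a summand of some $yby'$ with $y,y'\in\cB_a$. By Theorem \ref{Bthm}, graded morphisms between such products are spanned by tensor products of graded morphisms of the three factors. Hence an annular diagram with boundary in $\cB_a$ and with such a loop is a sum of composites $f_1f_2f_3$, where $f_1,f_3\in\Tube\cB_a$ and $f_2$ is a $b$-loop between objects of $T$. If the object of $\cZ(\cB_a)$ corresponding to $\se$ has no invertible summand, it follows that $\se(\Tube\cB)\se=\cO$, and $\se$ has no component in $\fb$.

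Otherwise $\se$ is equivalent to a subidempotent of a minimal idempotent $\se_\xi$ of $\Tube\Vect_T$. Here $\xi$ is a simple object of $\cZ(\Vect_T)=\Vect_T\boxtimes\Vect_T^{\rm rev}$, where the first factor is the central copy of $T$. Since $\fb$ has trivial charge, we may assume that $\xi$ lies in the second factor.

The simple objects of $\cB$ of type $w\in S_3$ span an invertible $\Vect_T$-bimodule category, which fixes the first factor and acts by $w$ on the second. For $w=a,b$ this is read off from $\cN$, and the general case follows by taking products along a reduced word. So the loops of type $w$ contribute rank one to the space of morphisms between $\se_\xi$ and $\se_{w\xi}$, and nothing to the other spaces.

If a simple reflection moves $\xi$, then $\se_\xi$ and its image are minimal idempotents of $\Tube\cB_a$ or $\Tube\cB_b$ which are linked by a non-zero morphism, so they are equivalent. We may therefore replace $\xi$ by any element of its orbit. Suppose that $\xi\neq0$. Since $3\nmid n$, its stabilizer has order at most two, and we may assume that the stabilizer lies in $\langle a\rangle$ or $\langle b\rangle$. Then $\se_\xi(\Tube\cB)\se_\xi$ is a corner of $\Tube\cB_a$ or $\Tube\cB_b$, so it is separable. Hence $\xi=0$.
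\end{proof}

In $\cZ(\cB_a)$, the idempotent $\se_0$ corresponds to the sum of two simple objects, whose underlying objects are $1$ and $1\oplus a$. By Lemma \ref{HC}, the only simple objects $y$ of $\cB_a$ or $\cB_b$ with $I(y)_\fb\neq0$ are $1$, $a$ and $b$.

The algebra $\se_0\End(I(1))=\se_0K_0(\cB)$ is the Hecke algebra of $S_3$. Its generators are $h_a=(d/n)a$ and $h_b=(d/n)b$, which satisfy $(h-q)(h+1)=0$. Its trivial, two-dimensional and sign representations correspond to three simple objects $\one$, $\Pi$ and $\Sigma$ of the center. Their dimensions are the generic degrees $1$, $q^2+q$ and $q^3$.

The two idempotents of $\Tube\cB_a$ under $\se_0$ give projective objects $P_1'$, with constituents $\one$ and $\Pi$, and $P_2'$, with constituents $\Pi$ and $\Sigma$. The three Schur elements are not units, so these projectives are indecomposable and lie in $\fb$. Thus
$$I(1)_\fb=P_1'\oplus P_2',\qquad I(a)_\fb\cong I(b)_\fb\cong P_2' .$$
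Every other constituent of $\fb$ has no summand in $\cB_a$ or $\cB_b$. We call these constituents \emph{cuspidal}.

\begin{lemma}\label{struct}
Let $P_3'=I(ab)_\fb$.
\begin{itemize}
\item[(1)] $I(\rho_c)_\fb\cong P_3'$ for $c\neq0$, and $I(\rho_0)_\fb\cong P_3'\oplus P_2'$.
\item[(2)] $F(\Pi)=1\oplus1\oplus a\oplus b\oplus\rho_0$.
\item[(3)] $P_3'$ is indecomposable. Its constituents are $\Sigma$ and the cuspidal objects of $\fb$, each occurring once.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Rotation of the annulus gives $I(ba)\cong I(ab)$ and $I(aba)\cong I(aab)$. The second isomorphism carries $X_1^y$ to $U_1^{\pm y}$, times a scalar and a central $T$-loop. On $\fb$ it therefore matches the projections $p_c(X_1)$ with the projections $p_{c'}(U_1)$. The latter cut $aa$ into the objects $x\alpha_a\oplus a$, $x\in A$. So
$$I(\rho_c)_\fb\cong I(ab)_\fb\oplus I(x\alpha_a\cdot b)_\fb$$
for a bijection $c\mapsto x$. The last term is $P_2'$ for one value of $c$, and is zero otherwise. This value is $c=0$, because $\tau\rho_c\cong\rho_{-c}$.

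(2) By (1), the underlying object of a constituent $V$ of $\fb$ is determined by $[V:1]$, $[V:a]$ and $[V:ab]$. For $V=\Pi$ and $V=\Sigma$ we get
\begin{align*}
q^2+q&=2+2d+qd+[\Pi:ab](2d^2+d^3),\\
q^3&=1+2d+qd+[\Sigma:ab](2d^2+d^3).
\end{align*}
Since $q=1+d$, these equations give $[\Pi:ab]=0$ and $[\Sigma:ab]=1$.

(3) A cuspidal object contains $ab$ by (1), and contains it once by Lemma \ref{multone}. So the indecomposable summands of $P_3'$ have disjoint sets of constituents. A summand without the constituent $\Sigma$ would have no morphisms to the other indecomposable projectives of $\fb$. This is impossible, because $\fb$ is a block.
\end{proof}

From now on $\Pi$ denotes the lattice $\ker(P_1'\to\one)$. Since $P_1'$ is the projective cover of $\one$, we have $\sigma\Pi\cong\Pi$. We fix an equivariant structure on $\Pi$.

\begin{lemma}\label{Pi}
\begin{itemize}
\item[(1)] The lattice $\Hom(1,F(\Pi))$ is free over $\langle\sigma\rangle$.
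\item[(2)] $(\Pi\otimes\Pi^*)_\fb\cong\one\oplus P_2'\oplus P_2'$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The Hecke module $\Hom(1,F(P_1'))$ has a basis $v_0$, $v_1=h_bv_0$, $v_2=h_av_1$, where $h_av_0=qv_0$. The submodule $\Hom(1,F(\Pi))$ has the basis $v_1-qv_0$, $v_2-q^2v_0$. The first vector is an eigenvector of $h_b$, while $h_a$ maps it to the second. So $h_a\not\equiv h_b\pmod\fp$ on this submodule. Since $\sigma$ conjugates $h_a$ to $h_b$, it is not a scalar modulo $\fp$. The lattice has rank two, so it is free.

(2) Apply Schanuel's lemma to the sequences
$$0\to\Pi\otimes\Pi^*\to P_1'\otimes\Pi^*\to\Pi^*\to0,\qquad 0\to\one\to P_1'^*\to\Pi^*\to0 .$$
It shows that $\Pi\otimes\Pi^*$ is the sum of $\one$ and a projective object. The projective part does not contain $P_1'$, since $\one$ occurs only once as a constituent. Suppose that it contains $i$ copies of $P_2'$ and $j$ copies of $P_3'$.

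The object $\Pi\otimes\Pi^*$ has trivial charge, and the part of $I(1)$ of trivial charge lies in $\fb$. Counting the multiplicity of $1$ gives
$$1+3i+j=\operatorname{rank}\End(F(\Pi))=7 .$$
On the other hand, $1+i$ is the rank of $\Hom(P_1',\Pi\otimes\Pi^*)$. This is the space of endomorphisms of $F(\Pi)$ which commute with the half-braidings with $\cB_a$. As an object with these half-braidings, $F(\Pi)$ splits into at least three summands, namely $1$, $1\oplus a$ and $b\oplus\rho_0$. Hence $i\geq2$, which forces $i=2$ and $j=0$.
\end{proof}

\section{Lifting to characteristic zero}\label{lift}

We begin with two computations inside $\cC_k$. Note that $N=1$ in $k$.

\begin{lemma}\label{H2}
$H^2(\cC_k)=0$.
\end{lemma}

\begin{proof}
A cocycle is a natural family $\phi_{x,y}\in\End(xy)$ with
$$\phi_{x,y}\otimes1+\phi_{xy,z}=1\otimes\phi_{y,z}+\phi_{x,yz}.$$
Since $A$ has odd order, $\Vect_A$ and its bimodule functors have no infinitesimal deformations. After subtracting a coboundary, we may therefore assume that $\phi_{x,y}=0$ when $x$ or $y$ is invertible.

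The cocycle identity then says that $\phi$ is compatible with multiplication by invertible objects on the left, in the middle and on the right. For $c\neq0$, the left and middle actions of $G$ generate a Heisenberg group on $\Hom(c\rho,\rho\rho)$. This space has dimension $N$, so it is irreducible. Thus $\phi$ acts on it by a scalar $\phi(c)$. Likewise $\phi$ acts by a single scalar $\phi_0$ on the invertible summands of $\rho\rho$.

Fix $0\neq w\in\Gamma$. For $e\neq0,w$, let $p_e$ be the projection on $\Hom(w\rho,\rho\rho\rho)$ which fuses the first two factors to $e\rho$. Let $p_e'$ be the projection which does the same for the last two factors. The cocycle identity reads
\begin{equation}\label{coc}
\sum_e(\phi(e)+\phi(w-e))p_e=\sum_f(\phi(f)+\phi(w-f))p_f' .
\end{equation}
Put $W(e,f)=\tr(p_ep_f')$. The involution $\ddagger$ identifies $\Hom(w\rho,\rho\rho\rho)$ with its dual and reverses the order of the factors, so $W(e,f)=W(f,e)$. Rotation by one strand gives $W(e,f)=W(f,w-e)$. Hence $W(e,f)=W(e,w-f)$.

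Multiply \eqref{coc} by $p_e$ and take the trace. On the right, the terms for $f$ and $w-f$ cancel, and the term with $2f=w$ is zero. On the left, $\tr p_e=N^2=1$. Therefore $\phi(e)=\phi(w-e)$. As $w$ was arbitrary, $\phi$ is constant on $\Gamma\setminus\{0\}$. Subtracting a further coboundary, we may assume that this constant is zero.

On $\Hom(\rho,\rho\rho\rho)$, the cocycle identity now reads $\phi_0p=\phi_0p'$. Here $p$ and $p'$ fuse the first two and the last two factors to invertible objects. We have $p\neq p'$, because by rigidity a cup on the first two strands has non-zero composition with every non-zero morphism from the last two strands to $c\rho$. Hence $\phi_0=0$.
\end{proof}

\begin{lemma}\label{gelfand}
In $\cZ(\cC_k)$, the involution $\ddagger$ is the identity on the component of $\End(I(\rho))$ on which the $G$-loops act trivially.
\end{lemma}

\begin{proof}
We argue as in Lemma \ref{multone}, with Tate cohomology in place of the trace. Write
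$$Z=\End(I(\rho))=\bigoplus_{z,y}\Hom(\rho z,y)\otimes\Hom(y,z\rho).$$
The involution sends $(z,y)$ to $(z^\ddagger,y^\ddagger)$ and exchanges the two factors. A fixed pair contributes $\dim\Hom(\rho z,y)$ to $\dim\hH(Z,\ddagger)$.

There are $2N(N+4)$ non-zero summands in which $z$ or $y$ is invertible. They have dimension one, and $2(N+4)$ of them are fixed. The other non-zero summands are all fixed, and their factors have dimension $N$. Hence $\dim Z=N\dim\hH(Z,\ddagger)$.

The $G$-loops split $Z$ into $N$ isomorphic components, indexed by the characters of $G$. Since $\ddagger$ inverts these characters, only the trivial component $Z_1$ contributes to $\hH(Z,\ddagger)$. So $\dim\hH(Z_1,\ddagger)=\dim Z_1$, which means that $\ddagger$ is the identity on $Z_1$.
\end{proof}

The block $\fb$ determines a direct summand $\widehat\fb$ of $\cZ(\cC_k)$, which contains $\one$. It has the projective generators
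$$P_\one=\widehat{I(1)_\fb},\qquad Q_c=\widehat{I(\rho_c)_\fb}\quad(c\in\Gamma).$$
Let $m$ be the number of cuspidal constituents of $\fb$ which are fixed by $\sigma$.

For each $\sigma$-fixed constituent $V$, choose an equivariant structure over $K$. Let $t_V(y)$ be the trace of $\sigma$ on $\Hom(y,F(V))$. Then the trace of $\sigma$ on $\Hom(I(y),I(y')_\fb)$ is $\sum_Vt_V(y)t_V(y')$. By Lemma \ref{Pi}(1), we have $t_\Pi(1)=0$.

\begin{lemma}\label{simples}
The category $\widehat\fb$ has three simple objects $\one$, $H$ and $\pi$, with
$$F(H)=\bigoplus_{c\neq0}c\rho,\qquad F(\pi)=\rho .$$
Their projective covers are $P_\one$, $P_H\cong Q_c$ for any $c\neq0$, and $P_\pi=Q_0$. The object $P_\one$ is uniserial, with composition factors $\one,H,\one$. Moreover
$$\dim\End(P_H)=\dim\End(P_\pi)=m+1 .$$
\end{lemma}

\begin{proof}
The algebra $\End(P_\one)$ is the component of $K_0(\cC_k)\otimes k$ on which all invertible objects act as $1$. By \eqref{rules} it is $k[\rho]/(\rho^2-1)$, which is local. So $P_\one$ is the projective cover of $\one$.

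For $c\neq0$, the lattice $\Hom(I(\rho_c),I(1)_\fb)$ has rank one by Lemma \ref{struct}. Hence $\dim\Hom(Q_c,P_\one)=1$. On the other hand, \eqref{rules} gives
$$\Hom(I(\rho),I(1))=\bigoplus_z\Hom(\rho z,z)=0\quad\text{in }\cZ(\cC_k).$$
Thus $\Hom(Q_0,P_\one)=0$, and the heart $H=\rad P_\one/\operatorname{soc}P_\one$ has $F(H)=\bigoplus_{c\neq0}c\rho$.

The vanishing of $\Hom(Q_0,P_\one)$ also shows that $\sigma$ has trace zero on $\Hom(I(\rho_0),I(1)_\fb)$. Since $t_\Pi(1)=0$ and $t_\Sigma(1)=\pm1$, we get $t_\Sigma(\rho_0)=0$.

By Corollary \ref{pureend}, $\dim\End(Q_c)=\sum_Vt_V(\rho_c)^2$. Each fixed cuspidal object contributes $1$. In addition, $\Sigma$ contributes $1$ if $c\neq0$, and $\Pi$ contributes $1$ if $c=0$. So the dimension is $m+1$ in both cases.

By the same corollary, $\End(Q_c)$ is a quotient of the ring of $\sigma$-invariants in $\End(I(\rho_c)_\fb)$. For $c\neq0$ this ring is local, by Lemma \ref{struct}. It is also local for $c=0$. Otherwise $I(\rho_0)_\fb$ would have an equivariant summand isomorphic to $P_3'$, and since $\Hom(P_3',I(1))$ has rank one, we would get $\Hom(Q_0,P_\one)\neq0$.

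Thus every $Q_c$ is indecomposable. Comparing their morphisms to $P_\one$, we see that $Q_0$ is not isomorphic to any other $Q_c$, and that no $Q_c$ is isomorphic to $P_\one$. Let $\pi$ be the head of $Q_0$. The multiplicity of $y$ in the underlying object of a simple object is the multiplicity of its projective cover in $I(y)$. Hence $F(\pi)=\rho$. The remaining simple objects, other than $\one$, are the composition factors of $H$, each occurring once, and they are determined by their underlying objects.

It follows that $\ddagger$ fixes every simple object of $\widehat\fb$. It also fixes $H$, which is multiplicity free, so $H$ is semisimple. If $H$ has $r$ summands, then $\dim\Ext^1(H,\one)\geq r$. The sequence $0\to\one\to\rad P_\one\to H\to0$ gives an exact sequence
$$\Hom(\one,\one)\to\Ext^1(H,\one)\to\Ext^1(\rad P_\one,\one)=\Ext^2(\one,\one).$$
The last group vanishes by Lemma \ref{H2} and \eqref{DY}. Hence $r=1$.
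\end{proof}

\begin{lemma}\label{endo}
$\Ext^1(\pi,\pi)=\Ext^2(\pi,\pi)=0$.
\end{lemma}

\begin{proof}
By Lemmas \ref{struct}(2) and \ref{Pi}(1), the equivariant object $F(\Pi)$ is the sum of $\rho_0$ and an induced object. Hence $\widehat\Pi\cong\pi$. We claim that the component of $\pi\otimes\pi^*$ in $\widehat\fb$ is $\one$.

By \eqref{rules}, $F(\pi\otimes\pi^*)$ contains $1$ once and does not contain $\rho$. So it suffices to show that $\Hom(Q_c,\pi\otimes\pi^*)=0$ for $c\neq0$.

By Lemma \ref{Pi}(2), the constituents of $(\Pi\otimes\Pi^*)_\fb$ are $\one$, $\Pi$ and $\Sigma$. Let $\mu$ be the trace of $\sigma$ on the multiplicity space of $\Sigma$. The trace of $\sigma$ on $\Hom(1,F(\Pi\otimes\Pi^*))=\End(F(\Pi))$ is $1$. Since $t_\Pi(1)=0$, it is also $1\pm\mu$. Hence $\mu=0$.

The lattice $\Hom(I(\rho_c)_\fb,\Pi\otimes\Pi^*)$ is a summand of $\Hom(\rho_c,F(\Pi)\otimes F(\Pi)^*)$, so it is pure by Lemma \ref{pure}. Its trace is $\pm\mu=0$, so its Tate cohomology vanishes. This proves the claim.

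Now $\Ext^i(\pi,\pi)=\Ext^i(\one,\pi\otimes\pi^*)=\Ext^i(\one,\one)$. This vanishes for $i=1$ by Lemma \ref{simples}, and for $i=2$ by Lemma \ref{H2}.
\end{proof}

\begin{theorem}\label{H4}
In $\cZ(\cC_k)$, the third syzygy of $\one$ is $\pi$. Consequently
$$H^3(\cC_k)=H^4(\cC_k)=0 .$$
\end{theorem}

\begin{proof}
Let $Z_H=\End(P_H)$ and $Z_\pi=\End(P_\pi)$. Since $P_H$ is not simple, we have $m\geq1$, and so $P_\pi$ is not simple either. We know that $\Hom(P_\pi,P_\one)=0$ and $\Ext^1(\pi,\pi)=0$. Hence the head of $\rad P_\pi$ is a sum of $r\geq1$ copies of $H$. Let $\phi_1,\dots,\phi_r:P_H\to P_\pi$ define a projective cover of $\rad P_\pi$, and put $\psi_i=\phi_i^\ddagger:P_\pi\to P_H$.

We first show that $r=1$. The $\psi_j$ are linearly independent modulo the square of the radical. Suppose that there is a non-trivial relation $\sum_{i,j}c_{ij}\phi_i\psi_j=0$. It gives a morphism from $P_\pi$ to $\ker(P_H^{\oplus r}\to P_\pi)$ whose image is not contained in $\rad^2P_H^{\oplus r}$. Then $\pi$ occurs in the head of this kernel, which contradicts $\Ext^2(\pi,\pi)=0$. So the $\phi_i\psi_j$ are linearly independent. But Lemma \ref{gelfand} gives
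$$\phi_i\psi_j=(\phi_i\psi_j)^\ddagger=\phi_j\psi_i .$$
Hence $r=1$, and we write $\phi$ and $\psi$ for $\phi_1$ and $\psi_1$.

We now have
$$\Hom(P_H,P_\pi)=\phi Z_H,\qquad\Hom(P_\pi,P_H)=Z_H\psi,\qquad\rad Z_\pi=\phi Z_H\psi .$$
The last space has dimension $m$. The socle of $Z_H$ is spanned by the composite $P_H\to P_\one\to P_H$, so it is annihilated by $\phi$. Since $\dim Z_H=m+1$, it follows that $\phi Z_H$ and $Z_H\psi$ have dimension exactly $m$.

The trace pairing between these two spaces is nondegenerate. So $\psi\phi z=0$ implies $\phi z=0$, for $z\in Z_H$. Therefore $\psi\phi Z_H$ has dimension $m$, and it is the radical of $Z_H$. Since $Z_H$ is commutative by Lemma \ref{multone}, we also get $\psi Z_\pi=k\psi+\psi\phi Z_H\psi=Z_H\psi$.

We can now count composition factors.
\begin{center}
\begin{tabular}{c|ccc}
 & $\one$ & $H$ & $\pi$\\ \hline
$P_H$ & $1$ & $m+1$ & $m$\\
$P_\pi$ & $0$ & $m$ & $m+1$\\
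$\operatorname{im}\psi$ & $0$ & $m$ & $m$
\end{tabular}
\end{center}
The second syzygy of $\one$ is the kernel of the surjection $P_H\to\rad P_\one$. It contains $\operatorname{im}\psi$ and has the same composition factors, so the two are equal. The third syzygy is therefore $\ker\psi$, which is $\pi$ by the table. Finally
$$H^3(\cC_k)=\Hom(\pi,\one)=0,\qquad H^4(\cC_k)=\Ext^1(\pi,\one)=0 .\qedhere$$
\end{proof}

\section{De-equivariantization and examples}\label{deeq}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{H4}, the associator of $\cC_k$ lifts to $W(k)$. Rigidity is the non-vanishing of certain $6j$-symbols, so the lift is a fusion category, with the fusion rules \eqref{rules}.

By Lemma \ref{H2}, the pivotal structure and the half-braidings of the invertible objects lift as well. The dimension of an invertible object is a root of unity of odd order which is congruent to $1$, so it equals $1$. Since $\rho$ is self-dual, the pivotal structure is spherical.

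The dimension of $\rho$ is a root of $x^2=N+N(N+3)x$. This polynomial has discriminant $N(N+4)(N+1)^2$, so it is irreducible over $\mathbb Q$. We may therefore embed $W(k)$ in $\C$ so that $\dim\rho>0$. The resulting category $\cC_\gamma$ is pseudo-unitary, and
$$(\dim\rho)^2=N\epsilon^3,\qquad\dim\cC_\gamma=N(N+4)(1+\epsilon^3).$$

A quadratic category of type $(P,Q,m)$ has Frobenius-Perron dimension $|P||Q|(1+\eta)$, where $\eta>1$ satisfies $\eta+\eta^{-1}-2=m^2|P|^2|Q|$. Suppose that it is Morita equivalent to $\cC_\gamma$, so that the two dimensions agree. Dividing each dimension by its Galois conjugate gives $\eta=\epsilon^3$. Hence
$$|P||Q|=N(N+4),\qquad m^2|P|^2|Q|=\epsilon^3+\epsilon^{-3}-2=N(N+3)^2 .$$
This is impossible, because $N+4$ is prime to $N(N+3)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Take $N=l^2$ and $\gamma=\left(\begin{smallmatrix}N+2&-1\\1&0\end{smallmatrix}\right)$, so that $G=\Z_{l^2}$ and $\Gamma=\Z_{l^2+4}$. The group $G$ lifts to a pointed subcategory of $\cZ(\cC_\gamma)$. Its braiding is nondegenerate, because its reduction is. The subgroup $L=lG$ is isotropic, and we de-equivariantize by $L$.

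The invertible objects of the new category form the group $G/L\times\Gamma$. The object $\rho$ splits into $l$ simple objects, one for each character of $L$. The braiding pairs $L$ and $G/L$ nondegenerately, and $l$ is odd. So $G/L$ acts freely and transitively on these $l$ objects, both by left multiplication and by conjugation.

Since $l$ is odd, one of these objects is self-dual, and we denote it by $\rho'$. Write $\rho'g=\varphi(g)\rho'$ for $g\in G/L$. Duality shows that $\varphi^2=1$, and freeness of conjugation shows that $1-\varphi$ is injective. Hence $\varphi=-1$. The elements of $\Gamma$ centralize $L$, so they still commute with $\rho'$.

It follows that $\rho'^2$ is invariant under conjugation by $G/L$. So the multiplicity $m_c$ of $(g,c)\rho'$ in $\rho'^2$ does not depend on $g$. Squaring $\rho=\sum_gg\rho'$ and comparing with \eqref{rules} gives $l^2m_c=N(1-\delta_{c,0})$. This proves the fusion rules.

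The new category is pseudo-unitary, of dimension $l(N+4)(1+\epsilon^3)$. The last paragraph of the previous proof applies again, since it uses only that $N+4$ divides $|P||Q|$.
\end{proof}

\begin{example}
For $N=1$ the category has rank $10$, with group of invertible objects $\Z_5$. Here $\rho^2=1+\sum_{c\neq0}c\rho$ and $\dim\rho=2+\sqrt5$.
\end{example}

\begin{example}
For $N=7$ we have $G=\Z_7$ and $\Gamma=\Z_{11}$. The category has rank $88$, and $\dim\rho=35+4\sqrt{77}$.
\end{example}

\begin{example}
For $l=5$, Corollary \ref{maincor} gives a multiplicity-free category with group of invertible objects $\Z_5\times\Z_{29}$. The object $\rho^2$ contains all but five of the $145$ non-invertible simple objects, and $\dim\rho=70+13\sqrt{29}$.
\end{example}

\end{document}
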